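\documentclass{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\e}{\epsilon}
\newcommand{\de}{\partial}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{Im}

\begin{document}
\pagestyle{plain}
\title{One-sided smoothness of the wave trace\\ of a convex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded convex domain with $C^\infty$ boundary $Y$. Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $-\Delta$ on $\Omega$, with either the Dirichlet or the Neumann condition. We study the wave trace, the distribution
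\[
w(t)=\sum_{j=1}^\infty e^{-i\sqrt{\lambda_j}\,t}.
\]
By a \emph{geodesic} of $\Omega$ we mean a generalized geodesic in the sense of \cite{MS}, that is, a billiard trajectory that may glide along $Y$. Closed geodesics may be iterated. We call $w$ \emph{smooth from the right} at $T$ if on some interval $(T,T+\e)$ it agrees with a function in $C^\infty([T,T+\e])$.

\begin{thm}\label{plane}
Let $n=2$ and let $T$ be a positive integer multiple of the perimeter of $\Omega$. If every closed geodesic of length $T$ lies in the boundary, then $w$ is smooth from the right at $T$.
\end{thm}

The curvature is allowed to vanish, to any order and on whole arcs. When it is positive, the hypothesis says only that no ordinary periodic billiard orbit has length exactly $T$. This holds for generic domains (Section \ref{final}), and it cannot be omitted.

\begin{thm}\label{ellipse}
There is an ellipse, of perimeter $T$, whose Dirichlet wave trace satisfies $\lim_{t\to T^+}(t-T)w(t)\neq0$.
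\end{thm}

Colin de Verdi\`ere, Guillemin and Jerison \cite{CGJ1} proved Theorem \ref{plane} for the Dirichlet problem on the disk, and stated the expectation that it holds for any convex domain. Theorems \ref{plane} and \ref{ellipse} settle this question for smooth plane domains. The same authors later treated the Friedlander model \cite{CGJ2}. Both of their proofs start from separation of variables, and we know of no earlier result in a nonseparable case.

Our method also works in higher dimensions. Let $\Phi_r$ be the geodesic flow of $Y$, generated by $|\xi|^2/2$ on $T^*Y$, and put $\Fix=\{z\in S^*Y:\Phi_Tz=z\}$. As in \cite{DG}, $\Fix$ is \emph{clean} if it is a submanifold of $S^*Y$ whose tangent spaces are the fixed spaces of $d\Phi_T$ on $TS^*Y$. Consider the conditions
\begin{enumerate}
\item[(a)] $\Fix$ is clean;
\item[(b)] $Y$ is real analytic, with positive principal curvatures.
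\end{enumerate}

\begin{thm}\label{general}
Let $n\ge2$ and $T>0$, and assume {\rm(a)} or {\rm(b)}. If every closed geodesic of $\Omega$ of length $T$ lies in $Y$, then $w$ is smooth from the right at $T$.
\end{thm}

In the plane (a) always holds, so this contains Theorem \ref{plane}. Under (b), $w$ is smooth from the right at every $T>0$ that is not the length of an ordinary periodic orbit, however degenerate the closed geodesics of $Y$ may be. In the unit ball of any dimension ordinary orbits have algebraic length, so the theorem applies at every multiple of $2\pi$.

Andersson and Melrose \cite{AM} showed, for strictly convex domains, that $w$ is singular in $t>0$ only at lengths of closed geodesics; see \cite{PS} for general domains. Guillemin and Melrose \cite{GM} computed the singularity produced by a nondegenerate orbit with transversal reflections. The lengths of inscribed periodic polygons increase to the perimeter, and the singularities at these lengths were studied by Marvizi and Melrose \cite{MM} and by Vig \cite{V}. Koval and Vig \cite{KV} showed that different orbits of equal length can cancel to any finite order. These results do not describe $w$ at the length of a gliding ray itself.

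The mechanism is easiest to see in the plane. Let $x$ be arclength on $Y$, $\kappa$ the curvature, $y$ the distance to $Y$, and $\eta=\dot y$. The quantity $x+\frac23y\eta$ is continuous at reflections. Along a geodesic that follows the boundary, to leading order,
\[
\frac d{dt}\Big(x+\frac23y\eta\Big)=1+\frac13\Big(\kappa y+\frac{\eta^2}2\Big).
\]
At wavelength $h$, the uncertainty principle makes the last term at least $ch^{2/3}$ wherever $\kappa>0$. By time $T$ the wave has therefore overshot its starting point by many wavelengths, and it no longer contributes to the trace.

\section{Outline of the Proof}

We use the semiclassical calculus of \cite{Z}. Put $d=n-1$ and
\[
P=\sqrt{-\Delta},\qquad H=h^2P^2/2,\qquad U(r)=e^{-irH/h}.
\]
In a collar $0\le y<y_0$ we use the distance $y$ to $Y$ and the variable $z=(x,\xi)\in T^*Y$. Multiplying by the square root of the Jacobian, we identify $L^2$ of the collar with $L^2([0,y_0)\times Y)$. A \emph{tangential} operator is an $h$-pseudodifferential operator on $Y$, depending on $y$, with symbol in $C_c^\infty([0,y_0)\times T^*Y)$.

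The main estimate is local, and involves no orbits other than those through one point.

\begin{thm}\label{main}
Assume {\rm(a)} or {\rm(b)}. Let $z_0\in S^*Y$, and suppose that every closed geodesic of $\Omega$ of length $T$ through $z_0$ lies in $Y$. Then there are $\e>0$ and a neighborhood $\mathcal U$ of $(0,z_0)$ such that
\[
\Tr\big(\psi(hP)e^{-itP}X\big)=O(h^\infty)\qquad\text{uniformly for }T\le t\le T+\e,
\]
for all $\psi\in C_c^\infty(1-\e,1+\e)$ and all tangential $X$ supported in $\mathcal U$.
\end{thm}

If the principal curvatures are positive, a geodesic tangent to $Y$ stays in $Y$, so the hypothesis on $z_0$ is automatic.

We will write this trace as an oscillatory integral. Its phase comes from the geodesic flow of $Y$, and its amplitude $\omega$ contains all of the normal motion. The amplitude is not a symbol. We show instead that along certain lines it has only negative frequencies, in the following sense.

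A family $f=f_h$ of Banach space valued functions on an open interval $I$ is \emph{tempered} if $\|f^{(l)}\|\le C_lh^{-m-l}$ for some $m$ and all $l$. For bounded real $a=a(h)$, we write $f\in\cS(a)$ if $f$ is tempered and, for all $\chi\in C_c^\infty(I)$ and $\nu<1$,
\[
\int\chi(\theta)f(\theta)e^{-i\theta\sigma/h}\,d\theta=O(h^\infty)\qquad\text{uniformly for }\sigma\ge a+h^\nu.
\]
For tempered $f$ this Fourier transform is $O(h^{-m}\langle\sigma\rangle^{-l})$ for every $l$. Convolving Fourier transforms therefore gives
\begin{equation}\label{product}
\cS(a)\cdot\cS(a')\subset\cS(a+a').
\end{equation}
If all derivatives of $f$ are $O(h^{-m})$ with one $m$, then $f\in\cS(0)$. If $f\in\cS(-ch^{2/3})$ with $c>0$, then $\int\chi f\,d\theta=O(h^\infty)$. Such statements will always be uniform in auxiliary parameters.

\begin{prop}\label{monotone}
Let $\cK^1\subset\cK$ be Hilbert spaces, with inclusion of norm at most one. Let $K(s,\theta)$, for $s_0\le s\le s_1$ and $\theta\in I$, be Hermitian forms on $\cK^1$, each of whose $\theta$-derivatives $K,K',K'',\dots$ is bounded uniformly in $s,\theta,h$. Suppose that for some bounded $a=a(h)$,
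\begin{equation}\label{mono}
K'+a\ge0,\qquad \pm K^{(l)}\le C_l\,(K'+a)\quad(l\ge2).
\end{equation}
Let $u(s,\cdot)$ be tempered in $\cK^1$, uniformly in $s$, and satisfy $ih\de_su=Ku+O(h^\infty)$ in the dual of $\cK^1$. If $u(s_0,\cdot)\in\cS(0)$ in $\cK$, then $u(s_1,\cdot)\in\cS((s_1-s_0)a)$ in $\cK$.
\end{prop}

In Section \ref{local} we deduce Theorem \ref{general} from Theorem \ref{main}, construct $\omega$, and state its frequency bound, Theorem \ref{omega}. Section \ref{phase} derives Theorem \ref{main} from that bound. Proposition \ref{monotone} is proved in Section \ref{comm}, independently of everything else, and Theorem \ref{omega} in Section \ref{amplitude}. Section \ref{example} treats the ellipse.

\section{Localization Near a Gliding Ray}\label{local}

A \emph{ray} of energy $\tau^2/2$ is a geodesic run at speed $\tau>0$. It is a continuous curve in phase space, by which we mean $T^*\overline\Omega$ with each covector at the boundary identified with its reflection. Along rays of bounded speed, $y$ and $z$ are uniformly Lipschitz. Concatenations and uniform limits of rays are rays \cite[\S24.3]{Ho}.

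An \emph{interior} operator is an $h$-pseudodifferential operator with symbol in $C_c^\infty(T^*\Omega)$. A \emph{cutoff} is an element of the algebra generated by the identity and the tangential and interior operators. Its \emph{support} is its microsupport in phase space.

For $\varphi\in C_c^\infty(\R)$, the operator $\varphi(H)$ has rank $O(h^{-n})$, and by elliptic regularity each derivative of its kernel costs a factor $O(1/h)$. For the operators below that contain such a factor, an $O(h^\infty)$ bound in operator norm therefore implies the same bound in trace norm and for all derivatives.

Let $A$ be the symmetrization of $\tilde\chi(y)\,y\,hD_y$, where $\tilde\chi\in C_c^\infty([0,y_0))$ is real.

\begin{lem}\label{ad}
If each $Q_i$ is a tangential operator, an interior operator, or $A$, then $\ad_{Q_1}\cdots\ad_{Q_l}\varphi(H)=O(h^l)$.
\end{lem}

\begin{proof}
We may take the $Q_i$ self-adjoint. The unitary operator $W=\prod e^{i\theta_iQ_i/h}$ preserves the form domain of $H$, which we norm by $\|u\|+\|h\nabla u\|$. The quadratic form $W^{-1}HW$ has $\theta$-derivatives bounded uniformly in $h$. For $A$ this is a change of variables. For the other factors it is Egorov's theorem; note that conjugation by a tangential factor adds a tangential operator to $hD_y$. Hence, for bounded $\zeta$, the derivatives of order $l$ of $(W^{-1}HW-\zeta)^{-1}$ are $O(|\im\zeta|^{-l-1})$. By the Helffer--Sj\"ostrand formula, $W^{-1}\varphi(H)W$ has bounded derivatives. Now evaluate $\de_{\theta_1}\cdots\de_{\theta_l}$ at $0$.
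\end{proof}

The theorem of Melrose and Sj\"ostrand \cite{MS} says that the boundary wave front set of a solution of the Dirichlet or Neumann wave equation is a union of maximally extended generalized bicharacteristics. We need its semiclassical form. The passage between the two is standard (compare \cite{Le}), and we recall it.

\begin{lem}\label{propagation}
Let $B,B'$ be cutoffs and $\varphi\in C_c^\infty(0,\infty)$. If no ray with energy in $\supp\varphi$ runs from $\supp B$ to $\supp B'$ in a time $r\in[r_1,r_2]$, then $B'\varphi(H)U(r)B=O(h^\infty)$ uniformly on $[r_1,r_2]$.
\end{lem}

\begin{proof}
Split $\varphi$ into pieces of small support. By Fourier inversion, each piece of $\varphi(H)U(r)$ is, modulo $O(h^\infty)$, a superposition of operators $\psi(hP)e^{-itP}$ with $\psi$ supported near one speed $\tau$ and $t$ near $r\tau$. It suffices to treat these.

Suppose the estimate fails along a lacunary sequence $h_k$, on unit vectors $f_k$. Put $u_k(t)=\psi(h_kP)e^{-itP}Bf_k$. Each $u_k$ is recovered from the solution $u=\sum u_k$ by a cutoff in $h_kD_t$. So the wave front set of $u$ is the cone generated by the semiclassical wave front set of the sequence $(u_k)$. By \cite{MS}, we reach a contradiction once we show that the latter set lies in $\supp B$ at $t=0$.

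Near a point outside $\supp B$, choose self-adjoint tangential or interior operators $Q',Q,Q_1$, each equal to $1$ near the support of the one before, with $Q'$ elliptic at the point and $Q_1B=O(h^\infty)$. For every $l$,
\[
Q\psi(hP)B=Q\big(\ad_{Q_1}^l\psi(hP)\big)B+O(h^\infty)=O(h^l).
\]
Hence $e^{i\theta Q/h}u_k(0)\in\cS(0)$. Choose a real $F\in C_c^\infty(\R)$ with $F(H)=hP$ on the range of $\psi(hP)$. By Lemma \ref{ad}, Proposition \ref{monotone} applies to $K=\pm e^{i\theta Q/h}F(H)e^{-i\theta Q/h}$ with $a$ a large constant. It gives $e^{i\theta Q/h}u_k(t)\in\cS(a|t|)$. Applying $Q'$ gives $e^{i\theta/h}Q'u_k(t)\in\cS(a|t|)$, so $Q'u_k(t)=O(h^\infty)$ for $a|t|\le1/2$.
\end{proof}

\begin{lem}\label{words}
Let $B_0,\dots,B_{N-1}$ be cutoffs, $N\ge2$. Suppose that no closed ray with energy in $\supp\varphi$ and period $r\in[r_1,r_2]$ lies in $\supp B_j$ at time $jr/N$ for every $j$. Then, uniformly on $[r_1,r_2]$,
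\[
\Tr\big(\varphi(H)U(r/N)B_{N-1}\cdots\varphi(H)U(r/N)B_0\big)=O(h^\infty).
\]
\end{lem}

\begin{proof}
Split $[r_1,r_2]$ into short intervals. Split each $B_j$ into cutoffs whose supports meet the energy range in sets of small diameter. By Lemma \ref{propagation}, a term of the expanded trace is $O(h^\infty)$ unless each support is joined by a ray to the next one, in cyclic order. If such chains existed for arbitrarily fine splittings, a subsequence would converge to a closed ray of the excluded kind.
\end{proof}

Let $\psi\in C_c^\infty(1-\e,1+\e)$ and $|t-T|\le\e$. Choose $\varphi$ so that $\varphi(\tau^2/2)$ is $1$ for $|\tau-1|\le\e$ and $0$ for $|\tau-1|\ge2\e$, $\tau \ge 0$. Fourier inversion in $\tau^2/2$, followed by stationary phase in $\tau$, gives for each $N\ge1$
\begin{equation}\label{subord}
\begin{aligned}
\psi(hP)e^{-itP}&=\frac1{2\pi h}\int\Big(\int e^{i(r\tau^2/2-t\tau)/h}\psi(\tau)\tau\,d\tau\Big)\varphi(H)^NU(r)\,dr\\
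&=h^{-1/2}\int e^{-it^2/2rh}\alpha_0(t,r)\,\varphi(H)^NU(r)\,dr+O(h^\infty).
\end{aligned}
\end{equation}
Here $\alpha_0$ is bounded in $C^\infty$ and supported where $r=T+O(\e)$. Suppose that no closed unit speed geodesic of length $T$ meets the support of a cutoff $B$. Then for small $\e$, compactness and Lemma \ref{words} give
\begin{equation}\label{away}
\Tr\big(\psi(hP)e^{-itP}B\big)=O(h^\infty),\qquad|t-T|\le\e.
\end{equation}
In particular Theorem \ref{main} holds when $z_0\notin\Fix$.

\begin{proof}[Proof of Theorem \ref{general}]
Cover $\{0\}\times S^*Y$ by finitely many of the sets $\mathcal U$ of Theorem \ref{main}. Let $X$ be a sum of tangential operators supported in them, equal to $1$ near $\{0\}\times S^*Y$. Theorem \ref{main} and \eqref{away}, with $B=1-X$, show that $\Tr\psi(hP)e^{-itP}=O(h^\infty)$ on $[T,T+\e]$. The same holds for each $t$-derivative, since differentiation replaces $\psi$ by $-ih^{-1}\tau\psi$. If $\int\psi(\tau)\,d\tau/\tau=1$, then
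\begin{equation}\label{sum}
w(t)=\int_0^1\Tr\big(\psi(hP)e^{-itP}\big)\frac{dh}h+\text{a finite sum of exponentials},
\end{equation}
and the integral converges in $C^\infty([T,T+\e])$.
\end{proof}

From now on $z_0=(x_0,\xi_0)\in\Fix$. Let $\delta>0$ be small. The constants implied in $O(\delta)$ will not depend on $\delta$. Put $s_j=j/N$ and
\[
\cN(s,\delta)=\{(y,z):y<\delta,\ \dist(\Phi_{-sT}z,z_0)<\delta\}.
\]
Take $N$ so large that a ray of speed at most $2$ starting in $\cN(s_j,\delta)$ stays, for a time $2T/N$, in $\cN(s,2\delta)$ for all $s\in[s_j,s_{j+1}]$. For $1\le j<N$, let $X_j$ be tangential, supported in $\cN(s_j,\delta)$, and equal to $1$ near the closure of $\cN(s_j,\delta/2)$. Put $X_0=X$.

By compactness and the hypothesis on $z_0$, we can choose $\mathcal U\subset\cN(0,\delta)$ and $\e\le\delta$ so that every closed ray starting in $\mathcal U$, of speed $1+O(\e)$ and period $r=T+O(\e)$, is in $\cN(s_j,\delta/2)$ at time $s_jr$. For these $r$, Lemma \ref{words} lets us insert the $X_j$:
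\[
\Tr\big(\varphi(H)^NU(r)X\big)=\Tr(M_{N-1}\cdots M_0)+O(h^\infty),\qquad M_j=\chi(y)\varphi(H)U(r/N)X_j.
\]
Here $\chi$ is supported in the collar and equals $1$ for $y\le y_0/2$. These intermediate cutoffs are needed because a gliding ray may leave the boundary at a point of infinite flatness.

Next we factor out the motion along $Y$. Let $\Lambda$ be a self-adjoint $h$-pseudodifferential operator on $Y$ with compactly supported symbol, whose principal symbol is $|\xi|^2/2$ for $|\xi|\le2$. Put
\[
V(r)=e^{-ir\Lambda/h},\qquad E_j=V(s_{j+1}r)^{-1}M_jV(s_jr),\qquad E(r)=E_{N-1}\cdots E_0.
\]
Then $M_{N-1}\cdots M_0=V(r)E(r)$. For $r=T+O(\delta)$, Lemma \ref{propagation} shows that each $E_j$ is microlocalized on both sides where $y=O(\delta)$ and $z=z_0+O(\delta)$. Using coordinates near $x_0$, we regard these operators, modulo $O(h^\infty)$, as acting on $L^2(\R_+\times\R^d)$. With $\rho=1/r$ and $p=(\rho,x,\xi)$, define in terms of the kernel of $E$
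\begin{equation}\label{defomega}
\omega(p)=\iint E(1/\rho)(y,x';y,x)\,e^{i(x-x')\cdot\xi/h}\,dx'\,dy.
\end{equation}
This function is tempered in $p$.

Since $\xi_0\neq0$, a quadratic change of coordinates makes $\{d\xi=0\}$ transversal at $z_0$ to the preimage of the vertical space under $d\Phi_T$. In case (b) we use analytic coordinates. Near $(T,z_0)$, the condition $\Phi_r(x',\xi)\in T_x^*Y$ then determines $x'=x'(r,x,\xi)$, and
\[
\phi(r,x,\xi)=x'\cdot\xi+\tfrac r2|\xi|^2_{x'}
\]
generates the flow: $\de_\xi\phi=x'$, $\Phi_r(x',\xi)=(x,\de_x\phi)$, and $\de_r\phi=-|\xi|_{x'}^2/2$. Microlocally near $(z_0,z_0)$, the kernel of $V(r)$ is $(2\pi h)^{-d}\int e^{i(\phi(r,x,\xi)-x''\cdot\xi)/h}\alpha_1\,d\xi$, where $x''$ is the incoming variable and $\alpha_1(r,x,\xi)$ is bounded in $C^\infty$. Combining this with \eqref{subord}, we obtain
\begin{equation}\label{integral}
\Tr\big(\psi(hP)e^{-itP}X\big)=h^{-d-\frac12}\int e^{i\Psi(p)/h}e^{-i(t^2-T^2)\rho/2h}\alpha(p,t)\,\omega(p)\,dp+O(h^\infty),
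\end{equation}
where
\[
\Psi(p)=\phi(1/\rho,x,\xi)-x\cdot\xi-T^2\rho/2.
\]
The function $\alpha$ is bounded in $C^\infty$ and supported in a ball $|p-p_0|\le C_*\delta$ about $p_0=(1/T,z_0)$.

Write $\cR p=(\rho,0,\xi)$ for the radial vector at $p$.

\begin{thm}\label{omega}
There are $\delta_0,C_1>0$ with the following property. If $\delta$ is small and then $N$ is large, there is $c>0$ such that, uniformly for $|p-p_0|\le3C_*\delta$ and $|v|\le\delta_0$, the function
\[
\theta\mapsto\omega(p_\theta),\qquad p_\theta=p+\theta(\cR p+v),\quad|\theta|<\delta,
\]
belongs to $\cS(b-ch^{2/3})$ with $b=C_1\delta|v|^2$. If the principal curvatures of $Y$ are positive, one may take $b=0$.
\end{thm}

\section{Nonstationary Phase}\label{phase}

Assuming Theorem \ref{omega}, we show that \eqref{integral} is $O(h^\infty)$ for $T\le t\le T+\e$. This will prove Theorem \ref{main}.

The function $x'$ is homogeneous of degree $0$ in $(\rho,\xi)$, so $\Psi$ is homogeneous of degree $1$. Thus $\cR p\cdot\nabla\Psi=\Psi$, and $\Psi$ vanishes at its critical points. Moreover
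\[
\nabla\Psi=\Big(\tfrac12\big(r^2|\xi|^2_{x'}-T^2\big),\ \de_x\phi-\xi,\ x'-x\Big),
\]
so the critical points correspond to closed geodesics of $Y$ of length $T$. Near $p_0$ we have
\begin{equation}\label{loj}
|\Psi|\le C_0|\nabla\Psi|^{1+\gamma},
\end{equation}
with $\gamma=1$ in case (a) and some $\gamma\in(0,1]$ in case (b). In case (b) this is the gradient inequality of \L ojasiewicz \cite{Lo}, valid for any analytic function near a critical point where it vanishes. In case (a), the point $z=(x',\xi/|\xi|_{x'})$ satisfies $\dist(\Phi_Tz,z)=O(|\nabla\Psi(p)|)$, and cleanness gives $\dist(z,\Fix)=O(|\nabla\Psi(p)|)$. So $p$ is within $O(|\nabla\Psi(p)|)$ of a critical point, at which $\Psi$ vanishes to second order.

\medskip\noindent\emph{Case} (a).
For each $p$, put $g=|\nabla\Psi(p)|$ and $v=-(C_0+2)\nabla\Psi(p)=O(\delta)$. Write $p_\theta=(\rho_\theta,x_\theta,\xi_\theta)$ and $\lambda=1+\theta$. By homogeneity,
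\[
\Psi(p_\theta)=\lambda\Psi(q_\theta),\qquad q_\theta=(\rho_\theta/\lambda,x_\theta,\xi_\theta/\lambda).
\]
Here $q_0=p$, $\de_\theta q_\theta=v+O(\delta g)$, and every $\theta$-derivative of $q_\theta$ is $O(g)$. For small $\delta$ it follows that
\[
\de_\theta\Psi(p_\theta)=\Psi(p)+v\cdot\nabla\Psi(p)+O(\delta g^2)\le-g^2,\qquad\de_\theta^l\Psi(p_\theta)=O(g^2).
\]
Proposition \ref{monotone}, with the scalar $K=-\Psi(p_\theta)$, gives $e^{i\Psi(p_\theta)/h}\in\cS(-g^2/2)$. Since $t\ge T$ and $\de_\theta\rho_\theta>0$, the factor $e^{-i(t^2-T^2)\rho_\theta/2h}$ is in $\cS(0)$. Finally $b\le g^2/2$ for small $\delta$. By \eqref{product}, the integrand $F$ of \eqref{integral} satisfies $F(p_\theta)\in\cS(-ch^{2/3})$.

For $\theta$ near $0$, the map $p\mapsto p_\theta$ is a local diffeomorphism close to the identity, with smooth Jacobian $J(p,\theta)$. If $\chi_0$ has small support and integral one, then
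\[
\int F\,dp=\int\Big(\int\chi_0(\theta)J(p,\theta)F(p_\theta)\,d\theta\Big)dp=O(h^\infty).
\]

\medskip\noindent\emph{Case} (b).
Now $b=0$. Cut $\omega$ off smoothly to $|p-p_0|<2C_*\delta$, without changing it on $\supp\alpha$, and let $\hat\omega(\mu)=\int e^{-i\mu\cdot p/h}\omega\,dp$. Call $\zeta$ \emph{admissible} if $|\zeta-\cR p_0|\le\delta_0/2$. Averaging as above over the translations $p\mapsto p+\theta\zeta$, Theorem \ref{omega} shows that $\hat\omega(\mu)=O(h^\infty)$ unless
\begin{equation}\label{cone}
\mu\cdot\zeta\le-\tfrac c2h^{2/3}\quad\text{for all admissible }\zeta.
\end{equation}
Also $\hat\omega=O(h^{-m}\langle\mu\rangle^{-l})$ for every $l$. The factor $e^{-i(t^2-T^2)\rho/2h}$ shifts $\mu$ in a direction that preserves \eqref{cone}. So it suffices to prove, uniformly under \eqref{cone}, that
\begin{equation}\label{scalar}
\int e^{i\Theta(p)/h}\alpha\,dp=O(h^\infty),\qquad\Theta=\Psi+\mu\cdot p.
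\end{equation}

We move the contour to $p+i\sigma Z(p)$, $0\le\sigma\le h^\nu$, where
\[
Z=-\cR p+\Gamma^{\beta-1}\nabla\Psi,\quad\Gamma=(|\nabla\Psi|^2+h^2)^{1/2},\quad\beta=\frac\gamma2,\quad\frac1{3(1+\beta)}<\nu<\frac13.
\]
For small $\delta$ and $h$, the vector $-Z$ is admissible. Since $\Psi$ is linear along radial lines, $\Psi'''(\cR p,\cR p,\cR p)=0$, and so $\Psi'''(Z,Z,Z)=O(\Gamma^\beta)$. Taylor's formula gives
\[
\sigma^{-1}\im\Theta(p+i\sigma Z)\ge\tfrac c2h^{2/3}-|\Psi|+\Gamma^{1+\beta}-h^{1+\beta}-Ch^{2\nu}\Gamma^\beta-Ch^{4\nu}.
\]
By \eqref{loj}, $|\Psi|\le\frac12\Gamma^{1+\beta}$. By Young's inequality, $Ch^{2\nu}\Gamma^\beta\le\frac12\Gamma^{1+\beta}+C'h^{2\nu(1+\beta)}$. The right side above is therefore at least $\frac c4h^{2/3}$.

Extend $\alpha$ almost analytically and apply Stokes' formula. Since $DZ=O(1/h)$, all Jacobians are polynomially bounded. On the final contour $|e^{i\Theta/h}|\le\exp(-\frac c4h^{\nu-1/3})$. On the intermediate ones $|e^{i\Theta/h}|\le1$ and $\bar\de\alpha=O(h^\infty)$. This proves \eqref{scalar}.

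\section{A Positive Commutator Estimate}\label{comm}

We prove Proposition \ref{monotone}. Replacing $K$ by $K+\theta a$ and $u$ by $e^{-i(s-s_0)\theta a/h}u$, we may assume $a=0$. Multiply $u$ by $\chi(\theta)$, which does not affect the equation. Then cut $K$ off outside a neighborhood of a compact interval $I'\subset I$ containing $\supp\chi$ in its interior.

Fix $\nu<1$, and put $\hbar=h^{1-\nu}$ and $D=\hbar D_\theta$. For real $\eta\in C_c^\infty(0,\infty)$, define
\[
g(\sigma)=\int_{-\infty}^\sigma\eta^2,\qquad J(\eta)=\int_{s_0}^{s_1}\!\int_{I'}K'\big(\eta(D)u,\eta(D)u\big)\,d\theta\,ds\ge0.
\]
Outside $I'$, $\eta(D)u$ is $O(h^\infty)$ in $L^2(d\theta;\cK^1)$. With the inner product of $L^2(d\theta;\cK)$,
\[
\frac d{ds}\langle g(D)u,u\rangle=\frac ih\langle[K,g(D)]u,u\rangle+O(h^\infty).
\]
We apply the composition formula $g(D)K\sim\sum_l\frac{(-i\hbar)^l}{l!}K^{(l)}g^{(l)}(D)$, and the same formula for $\eta(D)K'$. For any $M$ this gives
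\[
\frac ih[K,g(D)]=-\frac\hbar h\Big(\eta(D)K'\eta(D)+\sum_{l=2}^M\hbar^{l-1}i^{l-1}\tilde\eta(D)K^{(l)}\eta_l(D)+O(\hbar^M)\Big).
\]
The $\eta_l$ are real and supported in $\supp\eta$. The factor $\tilde\eta(D)$, with $\tilde\eta\in C_c^\infty(0,\infty)$ equal to $1$ near $\supp\eta$, has been inserted at the cost of $O(\hbar^\infty)$. The remainder is a bounded form on $L^2(d\theta;\cK^1)$.

By \eqref{mono} and polarization, $|K^{(l)}(u_1,u_2)|\le C_l\big(K'(u_1,u_1)+K'(u_2,u_2)\big)$. By hypothesis $g(D)u(s_0)=O(h^\infty)$. Integrating in $s$, we find
\[
\frac h\hbar\langle g(D)u(s_1),u(s_1)\rangle+J(\eta)\le C\hbar\Big(J(\tilde\eta)+\sum_{l=2}^MJ(\eta_l)\Big)+O(\hbar^Mh^{-2m}),
\]
where $m$ is the temperedness exponent of $u$. Both terms on the left are nonnegative, and $J(\eta)=O(h^{-2m})$ for every $\eta$. By induction on $k$, $J(\eta)=O(\hbar^kh^{-2m})$ for every $\eta$ and every $k$. Hence $\langle g(D)u(s_1),u(s_1)\rangle=O(h^\infty)$.

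Choose $\eta$ so that $g=1$ on $[1,\infty)$. Then the Fourier transform of $\chi u(s_1)$ is $O(h^\infty)$ in $L^2(\sigma\ge h^\nu)$. Its derivative is polynomially bounded, so it is $O(h^\infty)$ pointwise there. \qed

\section{The Frequencies of the Amplitude}\label{amplitude}

We prove Theorem \ref{omega}. In the collar, the quadratic form of $H$ is
\begin{equation}\label{form}
\tfrac12\|h\de_yu\|^2+\int\langle R(y)u,u\rangle\,dy+h^2\int_Y\beta_0\,|u(0,x)|^2\,dx.
\end{equation}
The smooth function $\beta_0$ comes from the Jacobian. The differential operator $R(y)$ on $Y$ has principal symbol $\frac12|(1-y\mathcal W)^{-1}\xi|^2$, where $\mathcal W\ge0$ is the shape operator. For $|\xi|\le2$, the principal symbol of $R(y)-\Lambda$ is therefore
\begin{equation}\label{e}
e(y,z)=\tfrac12\sum_{m\ge1}(m+1)y^m\langle\mathcal W^m\xi,\xi\rangle.
\end{equation}

\medskip\noindent\emph{Conjugation.}
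Write $p=(\rho,x_*,\xi_*)$, $v=(v_\rho,v_x,v_\xi)$, $p_\theta=(\rho_\theta,x_\theta,\xi_\theta)$ and $\lambda=1+\theta$. Let
\[
\mathsf T_\theta u(x)=e^{i\xi_\theta\cdot x/h}u(x-x_\theta),\qquad\mathsf D_\theta u(y)=\lambda^{1/3}u(\lambda^{2/3}y),
\]
and define, microlocally near the origin of $T^*\R^d$,
\[
G(s,\theta)=V(s/\rho_\theta)\,\mathsf T_\theta\,e^{is\theta|hD_x|^2/h}\,\mathsf D_\theta.
\]
For $s_j\le s\le s_{j+1}$, put
\[
u_j(s,\theta)=G(s,\theta)^{-1}\chi(y)\varphi(H)U\big((s-s_j)/\rho_\theta\big)X_j\,G(s_j,\theta).
\]
By Lemma \ref{propagation}, $u_j$ is microlocalized on both sides where $y+|x|+|\xi|=O(\delta)$. Let $\cK$ be the space of Hilbert--Schmidt operators on $L^2(\R_+\times\R^d)$. Let $\cK^1$ be the subspace where
\[
\|u\|_1^2=\|u\|^2+\|h\de_yu\|^2
\]
is finite, with $u=0$ at $y=0$ in the Dirichlet case. Here $y$ is the outgoing variable. Each $u_j$ is tempered in $\cK^1$.

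The product of the $u_j(s_{j+1},\theta)$ is
\[
\mathsf D_\theta^{-1}e^{-i\theta|hD_x|^2/h}\,\mathsf T_\theta^{-1}E(1/\rho_\theta)\mathsf T_\theta\,\mathsf D_\theta.
\]
Apply to it the functional $L(B)=\iint B(y,x';y,0)\,dx'\,dy$. The dilation does not affect the trace in $y$. The Fourier multiplier equals $1$ at $\xi=0$, so it does not affect the integral in $x'$. By \eqref{defomega},
\begin{equation}\label{L}
\omega(p_\theta)=L\big(u_{N-1}(s_N,\theta)\cdots u_0(s_1,\theta)\big)+O(h^\infty).
\end{equation}
After inserting fixed microlocal cutoffs, $L$ is a functional of norm $O(h^{-d})$ on the trace class, independent of $\theta$.

The initial values are $u_j(s_j,\theta)=G^{-1}BG$ with $B=\chi\varphi(H)X_j$. By Egorov's theorem, $(hD_\theta G)G^{-1}$ is microlocally a multiple of $A$ plus a pseudodifferential operator on $Y$, both smooth in $\theta$. So each $\theta$-derivative of $G^{-1}BG$ is a sum of conjugates of $l$-fold commutators of $B$, multiplied by $h^{-l}$. By Lemma \ref{ad} it has norm $O(1)$, and it has rank $O(h^{-n})$. Thus $u_j(s_j,\cdot)\in\cS(0)$ in $\cK$.

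By \eqref{form} and Egorov's theorem, $ih\de_su_j=Ku_j+O(h^\infty)$ with
\begin{equation}\label{K}
K(u,u)=\frac{\lambda^{4/3}}{2\rho_\theta}\|h\de_yu\|^2+\langle\Op(k)u,u\rangle+hK_1(u,u).
\end{equation}
Here $\Op$ is the Weyl quantization in $x$, and
\[
k=\theta|\xi|^2+\rho_\theta^{-1}e\big(\lambda^{-2/3}y,\ \Phi_{s/\rho_\theta}(x_\theta+x-2s\theta\xi,\ \xi_\theta+\xi)\big).
\]
The Hermitian form $K_1$ collects the lower order symbols and the boundary term. Since $h\|u(0)\|^2\le\|u\|_1^2$, it is $O(\|u\|_1^2)$, and so are all its $\theta$-derivatives. So far the symbols are defined only where $y+|x|+|\xi|=O(\delta)$; we extend them below.

\medskip\noindent\emph{Symbol inequalities.}
For $q=(\tilde\rho,\tilde z)$ near $p_0$, set $f(y,q)=\tilde\rho^{-1}e(y,\Phi_{s/\tilde\rho}\tilde z)$. By homogeneity,
\[
k=\theta|\xi|^2+\lambda f(\lambda^{-2/3}y,q_\theta),
\]
where
\[
q_\theta=\Big(\rho+\frac{\theta v_\rho}\lambda,\ x_*+x+\theta(v_x-2s\xi),\ \xi_*+\frac{\xi+\theta v_\xi}\lambda\Big).
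\]
Every $\theta$-derivative of $q_\theta$ is $O(\varkappa)$, where $\varkappa=|\xi|+|v|$.

Let $f_l=(y\de_y)^lf$. By \eqref{e} and convexity, $f_l/y$ is smooth and nonnegative, $f_l\le C_lf$, and $f_1=(1+O(y))f$. A smooth nonnegative function $F$ satisfies $|\nabla F|^2\le CF$ locally. Hence
\[
|\nabla_qf_l|\le C_l\sqrt{yf},\qquad|\nabla_q^if_l|\le C_{i,l}\,y\quad(i\ge2).
\]
With $f$ evaluated at $(\lambda^{-2/3}y,q_\theta)$, we obtain for small $\delta$
\[
\de_\theta k=|\xi|^2+f-\tfrac23f_1+O(\varkappa\sqrt{yf})\ge|\xi|^2+\tfrac14f-Cy\varkappa^2,
\]
and
\[
|\de_\theta^lk|\le C_l(f+y\varkappa^2)\qquad(l\ge2).
\]
Recall that $y=O(\delta)$. If $b=C_1\delta|v|^2$ with $C_1$ large, independent of $\delta$, it follows that
\begin{equation}\label{symb}
\de_\theta k+b\ge\tfrac15(|\xi|^2+f+b),\qquad|\de_\theta^lk|\le C_l(\de_\theta k+b)\quad(l\ge2).
\end{equation}
If the principal curvatures are positive, then $f\ge c_0y$. For small $\delta_0$ the term $Cy\varkappa^2$ is then at most $f/20$, and \eqref{symb} holds with $b=0$.

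The geodesic of $Y$ through $z_0$ is a closed curve in $\R^n$ whose acceleration has length $\langle\mathcal W\xi,\xi\rangle$. This must be positive somewhere. So if $\delta$ is small and $N$ is large, $f\ge c_0y$ throughout one interval $[s_j,s_{j+1}]$, which we call the \emph{curved step}.

Choose $0\le\chi_1(y,x,\xi)\le1$, equal to $1$ near the microsupports of the $u_j$ and supported where $y+|x|+|\xi|=O(\delta)$. Replace $k$ by $\chi_1k+(1-\chi_1)\theta$, and multiply the symbols in $K_1$ by $\chi_1$. This changes $Ku_j$ by $O(h^\infty)$. Now $\de_\theta k+b\ge0$ and the second inequality in \eqref{symb} hold everywhere. On the curved step,
\begin{equation}\label{curved}
\de_\theta k+b\ge c\min(y,1).
\end{equation}

\medskip\noindent\emph{Operator inequalities.}
We apply the sharp G\aa rding inequality in $x$ for each fixed $y$. First, for a suitable $C$,
\[
\cE(u)=\|h\de_yu\|^2+\langle\Op(\de_\theta k+b)u,u\rangle+Ch\|u\|^2\ge\|h\de_yu\|^2+h\|u\|^2.
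\]
For small $\delta_0$, the $\theta$-derivative of $\lambda^{4/3}/\rho_\theta$ has a positive lower bound. So \eqref{K} and \eqref{symb} give
\begin{equation}\label{op}
K'+b\ge c_1\cE-C'h,\qquad\pm K^{(l)}\le C_l\,\cE\quad(l\ge2).
\end{equation}
Thus \eqref{mono} holds on every step with $a=b+h^{3/4}$.

On the curved step we gain more. For $u\in H^1(\R_+)$ and $\ell>0$,
\[
\int_0^\ell|u|^2\le2\int_\ell^{2\ell}|u|^2+2\ell^2\int_0^{2\ell}|u'|^2.
\]
With $\ell=h^{2/3}$ this yields
\[
h^{2/3}\|u\|^2\le3\int\min(y,1)|u|^2\,dy+2\|hu'\|^2,
\]
with no boundary condition required. By \eqref{curved} and the sharp G\aa rding inequality, $\cE\ge c_2h^{2/3}$ on the curved step. By \eqref{op}, condition \eqref{mono} holds there with $a=b-\frac13c_1c_2h^{2/3}$.

Proposition \ref{monotone} now gives $u_j(s_{j+1},\cdot)\in\cS(a/N)$, with the value of $a$ belonging to step $j$. By \eqref{product} and \eqref{L},
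\[
\omega(p_\theta)\in\cS\Big(b+h^{3/4}-\frac{c_1c_2}{3N}h^{2/3}\Big).
\]
Since $h^{3/4}=o(h^{2/3})$, Theorem \ref{omega} follows. \qed

\section{An Exceptional Ellipse}\label{example}

We prove Theorem \ref{ellipse}. Take the ellipse $x^2/a^2+y^2=1$, $a>1$, of perimeter $8$, and put $c=\sqrt{a^2-1}$. The perimeter lies between $\pi(a+1)$ and $\pi\sqrt{2(a^2+1)}$. Hence $\sqrt2<a<1.6$, so that $c>1$ and $ac<2$. The minor axis, traversed back and forth twice, is a periodic orbit $\gamma$ of length $8$. We claim that no other ordinary orbit has this length.

We use the classical description of the elliptic billiard \cite{T}: the chords of an orbit either pass through the foci or touch one confocal conic. The only periodic orbit through the foci is the major axis, and $8$ is not a multiple of $4a$.

Suppose the conic is an ellipse. An orbit that winds around it once is a convex inscribed polygon, of length less than $8$. An orbit that winds $m\ge2$ times has length at least $m$ times the perimeter of the conic, hence more than $4cm>8$.

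In the remaining case the conic is a hyperbola or the minor axis. The vertices $P_i=(x_i,y_i)$ alternate between the upper and lower half planes. Their number $q$ is therefore even, and the length $\ell$ is at least $2\sum|y_i|$. Let $v_i$ be the unit velocity arriving at $P_i$, and let $n_i=(x_i/a^2,y_i)$. Joachimsthal's integral $J=n_i\cdot v_i$ is independent of $i$, and in this case exceeds $1/a$. We have $v_i-v_{i+1}=2Jn_i/|n_i|^2$, $P_i\cdot n_i=1$, and $|n_i|^2=(1+c^2y_i^2)/a^2$. Summation by parts gives
\[
\ell=\sum P_i\cdot(v_i-v_{i+1})>\sum\frac{2a}{1+c^2y_i^2}\ge\sum(2a-ac|y_i|)\ge2aq-\ell.
\]
So $\ell>aq$, which exceeds $8$ if $q\ge6$. If $q=2$, then $\ell=4$.

Let $q=4$, with the conic a hyperbola. By Poncelet's theorem, all orbits touching it have period four and the same length. Consider the one containing a vertical chord through a vertex of the hyperbola. It is symmetric in the major axis, so the opposite chord is vertical and passes through the other vertex. The orbit is thus a bow tie with vertices $(\pm x,\pm y)$, of length $4y+4\sqrt{a^2-c^2y^2}$. This must be stationary in $y$, which gives $y=1/c$ and $\ell=4(c+1/c)>8$. The claim follows.

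The linearized Poincar\'e map of $\gamma$ has eigenvalues $e^{\pm4i\vartheta}$, where $\cos\vartheta=1-2/a^2\in(0,1)$. So $\gamma$ is nondegenerate.

Now split the trace in \eqref{sum} using $X$ and $1-X$ as before. The part containing $X$ is smooth from the right at $8$, by Theorem \ref{main}. In the other part, \eqref{away} allows us to replace $1-X$ by a cutoff supported near $\gamma$ and equal to $1$ near $\gamma$. By the trace formula of Guillemin and Melrose \cite{GM}, the microlocal contribution of a nondegenerate orbit of length $8$ with transversal reflections is
\[
C(t-8-i0)^{-1}+O\big(\big|\log|t-8|\big|\big),\qquad C\neq0.
\]
Hence $(t-8)w(t)\to C$ as $t\to8^+$. \qed

\section{Final Remarks}\label{final}

Among plane domains of positive curvature, with the $C^\infty$ topology, the hypothesis of Theorem \ref{plane} holds at all multiples of the perimeter for a residual set. Indeed, fix $q$ and $m$. The domains with no $q$-periodic orbit of length $m|Y|$ form an open set, since $q$-periodic orbits stay uniformly transversal to the boundary. This set is also dense. A generic domain has only nondegenerate, hence finitely many, $q$-periodic orbits \cite{PS}, and a small deformation away from their vertices changes $|Y|$ without creating new ones.

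The bound $\cE\ge c_2h^{2/3}$ takes the place of the lower bound in \cite{CGJ1} on the derivative of a Bessel zero with respect to the order. The idea that such a bound produces one-sided smoothness is theirs. Here it is obtained from a dilation in the normal variable, in the spirit of Mourre's method \cite{Mo}, so neither Airy functions nor a glancing parametrix are needed. Proposition \ref{monotone} is a minimal velocity estimate, and its proof follows the iteration of Hunziker, Sigal and Soffer \cite{HSS}. Related uses of monotonicity to show that a trace is negligible are described in \cite{DS}.

For $n\ge3$ we have not treated boundaries that satisfy neither (a) nor (b). Some condition is to be expected, since the lengths of closed geodesics of a smooth hypersurface may accumulate at $T$ from the right. Nor does our argument describe how the singularities accumulate to the left of $T$.

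\end{document}
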